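\documentclass[11pt]{article}
\usepackage[british]{babel}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\title{Factorizations of Dirac hypergraphs of linear uniformity}
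\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baranyai's theorem decomposes the complete $k$-uniform hypergraph on $n$ vertices into perfect matchings for every divisor $k$ of $n$. Its recent minimum degree versions, due to Cheng, Glock and Lane and to Hou and Zhang, require $k$ to be fixed as $n$ grows. We show that $k$ may be linear in $n$. For every $\eps>0$ there is $C$ such that, whenever $k\mid n$ and $n\ge Ck$, every regular $k$-uniform hypergraph on $n$ vertices whose minimum $(k-1)$-degree is at least $\frac12+\eps$ times that of the complete hypergraph decomposes into perfect matchings. The same holds for $(k-s)$-degrees, for each fixed $s$. The constant $\frac12$ is optimal, and the range of $k$ is optimal up to the value of $C$.
\end{abstract}

\section{Introduction}
A \emph{$k$-graph} is a hypergraph in which every edge has $k$ vertices, and a \emph{$1$-factorization} is a partition of its edges into perfect matchings. A non-empty $k$-graph on $n$ vertices can only have a $1$-factorization if $k\mid n$ and it is \emph{regular}, meaning that all vertices lie in the same number of edges. Baranyai~\cite{Bar} proved in 1975 that the complete $k$-graph has a $1$-factorization whenever $k\mid n$. Unusually for an existence theorem in design theory, this does not require $n$ to be large compared with $k$. In this paper, we ask how much of this uniformity in $k$ survives when completeness is weakened to a degree condition.

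The \emph{minimum $\ell$-degree} $\delta_\ell(G)$ of a $k$-graph $G$ is the least number of edges containing a set of $\ell$ vertices. For graphs, Perkovic and Reed~\cite{PR} showed that degree $(\frac12+o(1))n$ forces a $1$-factorization in a regular graph of even order $n$. Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} found the exact bound for large $n$.

Glock, K\"uhn and Osthus~\cite{GKO} conjectured that $\delta_{k-1}(G)\ge(\frac12+o(1))n$ suffices for regular $k$-graphs with $k\mid n$. Joos, K\"uhn and Sch\"ulke~\cite{JKS} obtained an approximate decomposition, and Cheng, Glock and Lane~\cite{CGL} proved the conjecture by iterative absorption. Hou and Zhang~\cite{HZ} then showed that the threshold is asymptotically one half for every minimum $\ell$-degree, and also estimated the number of $1$-factorizations. In all these results, $k$ is fixed and $n$ is sufficiently large in terms of $k$. For a single perfect matching no such restriction is needed: R\"odl, Ruci\'nski, Schacht and Szemer\'edi~\cite{RRSS} gave a short proof that $\delta_{k-1}(G)\ge n/2+k/4$ suffices.

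We prove that the factorization theorem holds as soon as $n/k$ is a large constant.

\begin{theorem}\label{thm:main}
For all $\eps>0$ and $s\in\mathbb N$ there exists $C$ such that the following holds for all $k>s$ and all $n\ge Ck$ with $k\mid n$. If $G$ is a regular $k$-graph on $n$ vertices with
\[ \delta_{k-s}(G)\ge\Big(\frac12+\eps\Big)\binom{n-k+s}{s}, \]
then $G$ admits a $1$-factorization.
\end{theorem}

The case $s=1$ shows that the main theorem of~\cite{CGL} holds for all $n\ge C(\eps)k$. Our argument treats all $k$ above a constant, and we quote~\cite{HZ} for the finitely many remaining values. The constructions in Section~\ref{sec:lower} show that $\frac12$ cannot be lowered, that $C$ must be at least $\frac1{2\eps}-1$, and that $C$ must depend on $s$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
All hypergraphs have the same vertex set $V$ and are identified with their edge sets. We write
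\[ n:=|V|,\qquad m:=n/k\in\mathbb N,\qquad q:=\binom{n-1}{k-1}\ge m^{k-1}. \]
A family of subsets of $V$, possibly with repetitions, is \emph{$\theta$-sparse} if each vertex lies in at most $\theta q$ members. A \emph{splitting} of a set is a partition of it into $k$-sets. We write $S+u$ for $S\cup\{u\}$.

Hierarchies of constants are chosen from right to left. In particular, $1/k,1/m\ll\alpha$ means that $k$ and $m$ are both large in terms of $\alpha$. It implies no relation between $k$ and $m$. Constants hidden by $O(\cdot)$ never depend on $k$ or $m$.

\subsection{Required theorems}
\begin{theorem}[Hou, Zhang~{\cite[Theorem 1.5]{HZ}}]\label{thm:HZ}
Fix $1\le\ell<k$ and $0<\eps<\frac12$. If $n$ is a sufficiently large multiple of $k$, then every regular $k$-graph $G$ on $n$ vertices with $\delta_\ell(G)\ge(\frac12+\eps)\binom{n-\ell}{k-\ell}$ admits a $1$-factorization.
\end{theorem}

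The next theorem is the bipartite small-codegree theorem of Delcourt and Postle, with no forbidden submatchings. It places no bound on the number of vertices.

\begin{theorem}[Delcourt, Postle~\cite{DP}]\label{thm:DP}
There exists $a>0$ such that the following holds for all large $D$. Consider a multihypergraph on disjoint sets $A$ and $B$ in which each edge has at most four vertices, exactly one of them in $A$. Suppose that vertices of $A$ have degree at least $(1+D^{-a})D$, vertices of $B$ have degree at most $D$, and any two vertices lie in at most $D^{0.95}$ common edges. Then some matching covers $A$.
\end{theorem}

\begin{lemma}[Montgomery~{\cite[Lemma 10.7]{Mon}}]\label{lem:template}
There exists $h_0$ such that for every $h\ge h_0$ there is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\cup Z$, where $|X|=3h$ and $|Y|=|Z|=2h$, which has a perfect matching between $X$ and $Y\cup Z'$ for every $h$-set $Z'\subseteq Z$.
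\end{lemma}

Besides Chernoff's bound, we use two standard consequences of Azuma's inequality.

\begin{theorem}[see~\cite{McD}]\label{thm:McD}
Let $Y$ be a function of $t$ independent random variables, such that changing the $i$th variable changes $Y$ by at most $c_i$. Then for $a>0$, each of the events $Y\ge\E Y+a$ and $Y\le\E Y-a$ has probability at most $\exp(-a^2/(2\sum_i c_i^2))$. The same holds, with all $c_i=c$, for a function of a uniformly random $t$-subset which changes by at most $c$ when one element is exchanged.
\end{theorem}

\subsection{Functions on sets of a fixed size}
Let $U\subseteq V$ and $1\le j,j'\le|U|/4$. For a real function $\phi$ on $j$-sets, $\av\phi_U$ denotes its mean over $\binom Uj$. We omit $U$ when it is clear, and all norms are taken with respect to this mean. Let $\cP_d$ be the span of the functions $X\mapsto\one[S\subseteq X]$ on $\binom Uj$ with $|S|\le d$. The \emph{level-$d$ part} $\phi^{[d]}$ is the projection of $\phi$ onto the orthogonal complement of $\cP_{d-1}$ in $\cP_d$. Call $\phi$ \emph{regular} if $\sum_{X\ni v}\phi(X)$ does not depend on $v$, or equivalently if $\phi^{[1]}=0$. Define
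\[ T\phi(X):=\av\phi_{U\setminus X}\quad\text{for }X\in\tbinom U{j'},\qquad
\phi_{uv}(S):=\phi(S+u)-\phi(S+v)\quad\text{for }S\in\tbinom{U\setminus\{u,v\}}{j-1}. \]
The operators $T$ for $(j,j')$ and $(j',j)$ are adjoint.

\begin{fact}\label{fact}
Let $\lambda:=2\max(j,j')/|U|$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $T$ preserves levels, and $\|T\phi^{[d]}\|_2\le\lambda^d\|\phi^{[d]}\|_2$. Hence $|\av{\psi\,T\phi}-\av\psi\av\phi|\le\lambda\|\psi\|_2\|\phi\|_2$.
\item We have $\phi^{[1]}(X)=\sum_{v\in X}a_v$, where $\sum_{v\in U}a_v=0$ and $a_u-a_v=\av{\phi_{uv}}$. The function $T\phi^{[1]}$ has coefficients $-ja_v/(|U|-j')$. Moreover,
\[ \|\phi^{[1]}\|_2^2=\frac{j(|U|-j)}{|U|(|U|-1)}\sum_v a_v^2,\qquad
\|\phi^{[1]}\|_4^4\le3\Big(\frac j{|U|}\sum_v a_v^2\Big)^2+\frac j{|U|}\sum_v a_v^4. \]
\item $\sum_{u\ne v}\|(\phi_{uv})^{[d]}\|_2^2\le4(d+1)|U|^2j^{-1}\|\phi^{[d+1]}\|_2^2$.
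\end{enumerate}
\end{fact}
\begin{proof}
The levels are the eigenspaces of the Johnson scheme (see~\cite[Chapter 6]{GM}). On level $d$, the normalized adjacency operator of the Kneser graph has eigenvalue $(-1)^d\binom jd/\binom{|U|-j}d$, and the Laplacian of the Johnson graph has eigenvalue $d(|U|+1-d)$. This gives (i) for $j=j'$. In general, $T$ is the Kneser operator for the larger size composed with averaging over subsets or supersets, which is a level-preserving contraction.

The map $\phi\mapsto\phi_{uv}$ sends $\cP_{d+1}$ into $\cP_d$, and its adjoint sends $\cP_{d-1}$ into $\cP_d$. Hence $(\phi_{uv})^{[d]}=(\phi^{[d+1]})_{uv}$, and the Laplacian eigenvalue shows that the left side of (iii) equals $2(d+1)(|U|-d)\frac{|U|(|U|-1)}{j(|U|-j)}\|\phi^{[d+1]}\|_2^2$. The identities in (ii) are direct calculations. The fourth moment bound holds for sampling with replacement, and therefore without replacement by Hoeffding's comparison for convex functions~\cite[Theorem 4]{Hoe}.
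\end{proof}

\section{Proof outline and main lemmas}\label{sec:outline}
When $k$ is large, a $2k$-set has exponentially many splittings. This is the source of flexibility in our proof, and it is available however $m$ compares with $k$. We use the degree condition only through the following property.

\begin{definition}
A $2k$-set is \emph{$\alpha$-good} for a $k$-graph $H$ if at least an $\alpha$-proportion of its splittings are contained in $H$. We call $H$ \emph{$(\alpha,\kappa)$-rich} if, for every $k$-set $x\subseteq V$, all but at most a $\kappa$-proportion of the $2k$-sets containing $x$ are $\alpha$-good.
\end{definition}

\begin{theorem}\label{thm:rich}
Let $1/k,1/m\ll\alpha$. Every regular $(\alpha,e^{-\alpha k})$-rich $k$-graph admits a $1$-factorization.
\end{theorem}

Decreasing $\alpha$ weakens the hypothesis, so we assume throughout that $\alpha\le1/100$. The proof balances two estimates. We find an approximate decomposition whose error is exponentially small in $k$, and an absorber whose cost is polynomial in $k$. The first of these is as follows.

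\begin{lemma}[Approximate decomposition lemma]\label{lem:approx}
Let $1/k,1/m\ll c\ll\alpha$, and let $G$ be $r$-regular and $(\alpha,e^{-\alpha k})$-rich. Then $G$ contains $r$ edge-disjoint, possibly empty, matchings such that each vertex is missed by at most $e^{-ck}q$ of them.
\end{lemma}

The main work is the fractional version of this lemma. When $k$ is much larger than $\sqrt n$, almost every two $k$-sets intersect. Deleting the vertices of one edge then removes almost all edges, and may destroy regularity completely. We show that a weighted greedy process nevertheless uses the $k$-sets at nearly the correct rates, apart from an exceptional $o(1/m)$-proportion. Linear programming duality and Fact~\ref{fact} then deal with the exceptional sets. Finally, we round the fractional solution using Theorem~\ref{thm:DP}.

The remaining steps are greedy, and take place in subgraphs of the following kind.

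\begin{definition}
A $k$-graph $H$ is \emph{$\mu$-flexible} if, for every vertex $v$, all but at most an $e^{-\mu k}$-proportion of the $2k$-sets containing $v$ have a splitting contained in $H$. It is \emph{$(\mu,\theta)$-robust} if $H-Z$ is $\mu$-flexible for every $\theta$-sparse $k$-graph $Z$.
\end{definition}

\begin{lemma}[Cover-down lemma]\label{lem:cover}
Let $1/k,1/m\ll\mu$, let $\gamma q\ge1$, and let $d\ge k^9\gamma q$ be an integer. Suppose that $G$ is $r$-regular and contains $r$ edge-disjoint matchings such that each vertex is missed by at most $\gamma q$ of them. Let $H$ be $(\mu,3d/q)$-robust and edge-disjoint from $G$. Then there is a $d$-regular $H'\subseteq H$ such that $G\cup H'$ admits a $1$-factorization.
\end{lemma}

\begin{lemma}[Absorption lemma]\label{lem:absorb}
Let $1/k,1/m\ll\mu$ and $\theta\ge e^{-k}$. Let $R_0\subseteq R$ be $\theta$-sparse $k$-graphs, and let $H$ be $(\mu,k^{13}\theta)$-robust and edge-disjoint from $R$. Then there is $A\subseteq H$ such that $A\cup L$ admits a $1$-factorization for every $L\subseteq R$ with the same vertex degrees as $R_0$.
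\end{lemma}

To prove Theorem~\ref{thm:rich}, we set aside a sparse reserve $R$ and its absorber $A$. Lemmas~\ref{lem:approx} and~\ref{lem:cover} decompose everything else together with part of $R$, and $A$ absorbs the rest of $R$. The use of one efficient absorber for all leftovers in a reserve follows the refined absorption method of Delcourt and Postle~\cite{DP2}.

\subsection{Layout and organization}
Section~\ref{sec:rich} collects properties of rich and flexible $k$-graphs, and Section~\ref{sec:frac} solves the fractional problem. We prove Lemmas~\ref{lem:approx} and~\ref{lem:cover} in Section~\ref{sec:cover} and Lemma~\ref{lem:absorb} in Section~\ref{sec:absorb}. Theorems~\ref{thm:rich} and~\ref{thm:main} are deduced in Section~\ref{sec:main}. Section~\ref{sec:lower} contains the constructions, and Section~\ref{sec:conc} two open questions.

\section{Matchings in rich hypergraphs}\label{sec:rich}
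We first show that the degree condition implies richness, that random subgraphs inherit richness, and that richness implies robustness.

\begin{lemma}\label{lem:dirac}
Let $1/k,1/m\ll\alpha\ll\eps,1/s$. If $\delta_{k-s}(G)\ge(\frac12+\eps)\binom{n-k+s}s$, then $G$ is $(\alpha,e^{-\alpha k})$-rich.
\end{lemma}
\begin{proof}
Fix a $k$-set $x$, and let $x'$ be a uniformly random $k$-set disjoint from it. Let $y$ be a uniformly random $k$-subset of $x\cup x'$ conditioned on $k/4\le|y\cap x'|\le3k/4$. This event has probability at least $1-\eps/8$. Obtain $S$ from $y$ by deleting $s$ uniformly random vertices of $y\cap x'$. Then $Y:=\bP[y\in G\mid S,x']$ is the proportion of $s$-subsets of $x'\setminus S$ that form an edge with $S$.

Given $S$, the set $x'\setminus S$ is a uniformly random subset of $V\setminus(x\cup S)$ of some size $k'\ge k/4$. Thus $\E[Y\mid S]\ge\frac12+\eps-2s/m$, and exchanging one vertex changes $Y$ by at most $s/k'$. By Theorem~\ref{thm:McD}, $\bP[Y<\frac12+\frac\eps2]\le e^{-2\alpha k}$. By Markov's inequality, all but an $e^{-\alpha k}$-proportion of the sets $x'$ satisfy $\bP[Y<\frac12+\frac\eps2\mid x']\le\eps/8$. For these, $G[x\cup x']$ has density at least $\frac12+\frac\eps4$, so $x\cup x'$ is $\frac\eps2$-good.
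\end{proof}

\begin{lemma}\label{lem:random}
Let $1/k,1/m\ll\alpha$ and $\kappa:=e^{-\alpha k}\le p\le1$. Let $G$ be $(\alpha,\kappa)$-rich, and let $H$ contain each edge of $G$ independently with probability $p$. With probability at least $0.9$, $H$ is $2p$-sparse and $(\alpha p^2/4,2\kappa)$-rich.
\end{lemma}
\begin{proof}
Sparseness follows from Chernoff's bound. Let $\chi$ equal $1$ on $[0,\alpha p^2/4]$, equal $0$ on $[\alpha p^2/2,1]$, and be linear in between. Fix a $k$-set $x$, and let $\sigma(U)$ be the proportion of splittings of $U$ contained in $H-\{x\}$. Let $Y$ be the mean of
\[ \one[U\text{ is $\alpha$-good for }G]\,\chi(\sigma(U)) \]
over the $2k$-sets $U\supseteq x$. It suffices to show that $Y\le\kappa$ for every $x$.

Distinct splittings of $U$ have no common member, so $\E Y\le\kappa/2$ by Chernoff's bound. Let $\pi$ be the distribution of a uniformly random $k$-subset of a uniformly random $U\supseteq x$. Changing the status of a $k$-set $y\ne x$ changes $Y$ by at most $8\pi(y)/(\alpha p^2)$, and $\pi(y)\le(m-1)^{-1}\binom{2k}k^{-1}\le3^{-k}/m$. Since $\sum_y\pi(y)=1$, Theorem~\ref{thm:McD} gives
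\[ \bP[Y>\kappa]\le\exp(-\kappa^2\alpha^2p^43^km/512)\le\exp(-2^km). \]
A union bound over the at most $2^{km}$ sets $x$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:robust}
If $m\ge2$ and $\kappa+3\theta/\alpha\le e^{-\mu k}$, then every $(\alpha,\kappa)$-rich $k$-graph is $(\mu,\theta)$-robust.
\end{lemma}
\begin{proof}
Let $Z$ be $\theta$-sparse, and take a uniformly random splitting of a uniformly random $2k$-set $U\ni v$. The member containing $v$ lies in $Z$ with probability at most $\theta$, and the other with probability at most $2\theta$. So the probability that $Z$ meets an $\alpha$-proportion of the splittings of $U$ is at most $3\theta/\alpha$. The probability that $U$ is not $\alpha$-good is at most $\kappa$.
\end{proof}

Part (a) of the next lemma is an exchange argument in the spirit of Daykin and H\"aggkvist~\cite{DH}. Part (c) will let us simulate a missing edge.

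\begin{lemma}\label{lem:flex}
Let $1/k,1/m\ll\beta\ll\mu$. Let $H$ be $\mu$-flexible, let $x$ be a $k$-set, and let $B\subseteq V$ with $|B|\le\beta n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Suppose that $m\ge k^3$ and that $M$ is a family of at least $(1-2\beta)m$ disjoint $k$-subsets of $V\setminus x$. Then the union of $x$ and some $2k-1$ members of $M$ has a splitting contained in $H$.
\item If $k$ divides $|B|$, then $V\setminus B$ has a splitting contained in $H$.
\item There are a set $Q\subseteq V\setminus(B\cup x)$ with $|Q|\le\min(4k^2,\beta^2n)$ and $100$ edge-disjoint matchings in $H$, one with vertex set $Q\cup x$ and the others with vertex set $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a $2k$-set \emph{bad} if it has no splitting contained in $H$. Let $S,B'$ be disjoint sets with $1\le|S|\le1+5k/(\beta^2m)$ and $|B'|\le2\beta n$. A uniformly random $2k$-set through a fixed vertex of $S$ contains $S$ and avoids $B'$ with probability at least $m^{1-|S|}(1-3\beta)^{2k}\ge e^{-\mu k/2}$. Hence
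\begin{equation}\label{eq:flex}
\text{at most an $e^{-\mu k/2}$-proportion of the $2k$-sets $U$ with $S\subseteq U\subseteq V\setminus B'$ are bad.}
\end{equation}
By averaging, this also holds for $S=\emptyset$.

(a) Form a $2k\times k$ array whose first row is $x$ and whose other rows are distinct random members of $M$, each in random order. Each column consists of a vertex of $x$ and a uniformly random $(2k-1)$-subset of $\bigcup M$, conditioned on meeting no member of $M$ twice. This event has probability at least $1-2k^2/|M|\ge\frac12$. By~\eqref{eq:flex}, the expected number of bad columns is at most $2ke^{-\mu k/2}<1$.

(b) If $m\ge k^3$, then (a) shows that a splitting of $V\setminus B$ with the fewest non-edges has none. Suppose $m<k^3$. By~\eqref{eq:flex}, $V\setminus B$ contains an edge. Remove its vertices if $|V\setminus B|/k$ is odd, and partition the rest randomly into $2k$-sets. The expected number of bad parts is at most $k^3e^{-\mu k/2}<1$.

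(c) Let $t:=\min(2k,\lfloor\beta^2m/2\rfloor)\ge8$. Choose a uniformly random $2kt$-set $Q\subseteq V\setminus(B\cup x)$ and a uniformly random $2k$-set $U_0\subseteq Q$. Depending only on $U_0$, choose a $k$-set $e\subseteq U_0$, which is an edge if $U_0$ is not bad, and cut $x\cup(U_0\setminus e)$ into $t$ non-empty pieces of size at most $\lceil2k/t\rceil$. Distribute $Q\setminus U_0$ uniformly among the pieces so as to obtain $2k$-sets $U_1,\dots,U_t$. Given $Q$, also take $99$ independent uniformly random partitions of $Q$ into $2k$-sets.

The bound~\eqref{eq:flex} applies to each of these $O(k)$ sets, after conditioning on $U_0$ in the case of $U_1,\dots,U_t$. Also, a uniformly random $2k$-subset of $Q$ shares $k$ vertices with a given $2k$-set with probability at most $\binom{2k}kt^{-k}\le2^{-k}$. So with positive probability none of the sets is bad, and no part of the $99$ partitions shares $k$ vertices with another of the sets. The edge $e$ and splittings of $U_1,\dots,U_t$ then give the matching on $Q\cup x$, and the $99$ partitions give the others.
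\end{proof}

\begin{lemma}\label{lem:complete}
Let $1/k,1/m\ll\beta\ll\mu$. Let $\cW$ be a $\theta$-sparse family of non-empty sets, each of size divisible by $k$ and at most $\min(k^3,\beta n/2)$. Let $d\ge k^4\theta q$ be an integer, and let $H$ be $(\mu,d/q)$-robust. Then $\cW$ can be partitioned into $d$ possibly empty classes $\cW_i$ of pairwise disjoint sets, such that $H$ contains edge-disjoint matchings with vertex sets $V\setminus\bigcup\cW_i$, $1\le i\le d$.
\end{lemma}
\begin{proof}
Place the sets one at a time, each in a class which it does not meet and which covers at most $\beta n/2$ vertices so far. At most $k^3\theta q+2\theta q/\beta<d$ classes are unavailable. Then choose the matchings in turn by Lemma~\ref{lem:flex}(b), noting that the edges already used are $(d/q)$-sparse.
\end{proof}

\section{Fractional factorizations}\label{sec:frac}
We begin with a weighted form of Baranyai's theorem. Let $K\ge2$ and $n=NK+K'$, where $K\le K'<2K$. A \emph{frame} is a partition $(X_1,\dots,X_N,W)$ of $V$ into $K$-sets $X_i$ and a $K'$-set $W$. The \emph{densities} of a non-negative measure $P$ on frames are the functions $h$ on $\binom VK$ and $h'$ on $\binom V{K'}$ such that, for all $\phi$ and $\phi'$,
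\[ \av{h\phi}=\int\frac1N\sum_{i=1}^N\phi(X_i)\,dP,\qquad\av{h'\phi'}=\int\phi'(W)\,dP. \]

\begin{lemma}\label{lem:weighted}
Let $1/N\ll\eta,\rho\le1$, and let $f\colon\binom VK\to[\rho,1/\rho]$ be regular. Then some measure on frames has densities with $|h-f|\le\eta$ and $h'\le\eta N$ everywhere.
\end{lemma}

By rescaling $f$ and decreasing $\eta$ and $\rho$, we may assume that $\av f=1$. In Sections~\ref{sec:process} and~\ref{sec:dual}, asymptotic notation refers to $N\to\infty$ with $\eta$ and $\rho$ fixed. It is uniform in everything else, and in particular in $K$.

\subsection{A weighted greedy process}\label{sec:process}
Greedy matching processes guided by a regular weighting appear, for fixed uniformity, in work of Kwan, Safavi and Wang~\cite{KSW}. Here we cannot afford a union bound over the vertices, so we track two moments of the degree sequence.

\begin{lemma}\label{lem:process}
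There are a measure on frames and a family $\cA\subseteq\binom VK$ with $\av{\one_\cA}=o(1/N)$ such that $h\le f+\eta$ and $h'\le2$ everywhere, and $h\ge f-\eta$ outside $\cA$.
\end{lemma}
\begin{proof}
For $U\subseteq V$ and distinct $u,v\in U$, put $\delta_{uv}(U):=\av{f_{uv}}_{U\setminus\{u,v\}}$, and let
\[ B_2(U):=\frac1n\sum_{u\ne v}\delta_{uv}(U)^2,\qquad B_4(U):=\frac1n\sum_{u\ne v}\delta_{uv}(U)^4. \]
Call $U$ \emph{calm} if $B_2(U)\le N^{1/5}$ and $B_4(U)\le N^{-1/10}$. Since $f$ is regular, $B_2(V)=B_4(V)=0$.

Let $I:=N-\lfloor\eta\rho N/2\rfloor$ and $U_0:=V$. For $0\le i<I$, choose $X_{i+1}\in\binom{U_i}K$ with probability proportional to $f$ if $U_0,\dots,U_i$ are all calm, and uniformly otherwise. Put $U_{i+1}:=U_i\setminus X_{i+1}$. Finally, partition $U_I$ uniformly into $X_{I+1},\dots,X_N,W$.

Every $U=U_i$ has size $\Theta(n)=\Theta(NK)$. The level-one coefficients of $f$ on $U$ are $a_u=|U|^{-1}\sum_v\delta_{uv}(U)$. So Jensen's inequality gives
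\begin{equation}\label{eq:coeff}
\sum_ua_u^2=O(B_2(U)),\qquad\sum_ua_u^4=O(B_4(U)).
\end{equation}

\begin{claim}\label{clm:calm}
With probability $1-o(1)$, all of $U_0,\dots,U_I$ are calm.
\end{claim}
\begin{proof}[Proof of Claim]
Consider one weighted step $X$ from a calm set $U$, and omit $U$ from the notation. Fix distinct $u,v\in U$. Let $U':=U\setminus\{u,v\}$, and let $D:=f_{uv}$ on $\binom{U'}{K-1}$. If $X\subseteq U'$, then $\delta_{uv}$ changes by
\[ \xi(X)=\xi_{uv}(X):=\av D_{U'\setminus X}-\av D_{U'}. \]
Put $\omega_{uv}^2:=\sum_{d\ge1}2^{-d}\|D^{[d]}\|_2^2=O(1)$. By Fact~\ref{fact}(iii) and (i),
\begin{equation}\label{eq:omega}
\frac1n\sum_{u\ne v}\omega_{uv}^2=O(N),\qquad\|\xi\|_2=O(\omega_{uv}/N),\qquad\|\xi-\xi^{[1]}\|_2=O(\omega_{uv}/N^2).
\end{equation}

We first bound the drift. Extend $\xi^{[1]}$ to a level-one function $\tilde\xi$ on $\binom UK$ by giving $u$ and $v$ coefficient zero. Then $\|\tilde\xi\|_2=O(\omega_{uv}/N)$, and by~\eqref{eq:coeff},
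\[ |\av{f\tilde\xi}_U|\le\|f^{[1]}\|_2\|\tilde\xi\|_2=O\big(\sqrt{B_2/N}\,\|\tilde\xi\|_2\big). \]
The sets meeting $\{u,v\}$ form an $O(1/N)$-proportion, so they contribute $O(N^{-1/2}\|\tilde\xi\|_2)$ to $\av{f\tilde\xi}_U$. With~\eqref{eq:omega}, this gives
\begin{equation}\label{eq:drift}
\big|\E[\one_{X\subseteq U'}\,\xi(X)]\big|=O\big(\omega_{uv}N^{-3/2}\sqrt{B_2+1}\big).
\end{equation}

We next bound the fourth moment. Delete $K$ uniformly random vertices from $U'$ one at a time. The mean of $D$ on the current set, minus its initial value, is a martingale $M_0,\dots,M_K$ ending at $\xi$. By Fact~\ref{fact} with $j'=1$, deleting $z$ changes it by $O(|b_z|/N)$, where the $b_z$ are the current level-one coefficients of $D$. As $D$ is bounded, Fact~\ref{fact}(ii) shows that $b_z=O(1)$ and that the mean of $b_z^2$ is $O(1/K)$. So the increments $\Delta_i$ are $O(1/N)$ and have conditional variance $O(1/(N^2K))$. We use the inequality
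\begin{equation}\label{eq:quartic}
(a+b)^4\le a^4+4a^3b+8a^2b^2+3b^4.
\end{equation}
Since $\E M_i^2\le\E M_K^2=\sum_i\E\Delta_i^2$, it yields
\begin{equation}\label{eq:four}
\|\xi\|_4^4\le\sum_{i=1}^K\E[8M_{i-1}^2\Delta_i^2+3\Delta_i^4]=O(N^{-2}\|\xi\|_2^2).
\end{equation}

Pairs meeting $X$ drop out of $B_2$ and $B_4$, which only decreases these sums. Also, $X$ has bounded density with respect to the uniform distribution. By~\eqref{eq:omega}, \eqref{eq:drift} and the Cauchy--Schwarz inequality,
\[ \E B_2(U\setminus X)-B_2\le O\big(\sqrt{B_2N}\cdot N^{-3/2}\sqrt{B_2+1}+N^{-1}\big)=O\big((B_2+1)/N\big). \]
Using \eqref{eq:omega}--\eqref{eq:four}, together with $\delta_{uv},\omega_{uv}=O(1)$, we also obtain
\[ \E B_4(U\setminus X)-B_4\le O\big(B_2N^{-3/2}\sqrt{B_2+1}+B_2N^{-2}+N^{-3}\big)=O(N^{-6/5}). \]
Stop at the first set which is not calm, or at $U_I$. At that time $\E B_2=O(1)$ and $\E B_4=O(N^{-1/5})$. The claim follows from Markov's inequality.
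\end{proof}

\begin{claim}\label{clm:test}
Let $\phi$ be a $[0,1]$-valued function on $K$-sets or on $K'$-sets. Put $\phi_i:=\av\phi_{U_i}$ and $z:=\av\phi_V+1/N$. For $i\le I$,
\[ \E\phi_i=\phi_0+o(z),\qquad\E\phi_i^2=O(z^2),\qquad\E(\phi_i-\phi_0)^2=o(1). \]
\end{claim}
\begin{proof}[Proof of Claim]
Condition on the first $i$ steps, and let $w=O(1)$ be the density of $X_{i+1}$ on $\binom{U_i}K$. Either $w=1$, or $U_i$ is calm and $w=f/\av f_{U_i}$. In both cases, \eqref{eq:coeff} and Fact~\ref{fact} give
\[ \|Tw^{[1]}\|_4=O(N^{-1-11/40}),\qquad\|T(w-1-w^{[1]})\|_2=O(N^{-2}). \]
We have $\phi_{i+1}=T\phi(X_{i+1})$. Write $z_i:=\phi_i+1/N$. By H\"older's inequality, the conditional mean of $\phi_{i+1}-\phi_i$ is
\[ \av{\phi\,T(w-1)}_{U_i}=O\big(N^{-51/40}\phi_i^{3/4}+N^{-2}\phi_i^{1/2}\big)=O(N^{-41/40}z_i). \]
By Fact~\ref{fact}(i), its conditional second moment is $O(N^{-2}\phi_i)=O(z_i^2/N)$. Hence $\E z_{i+1}=(1+O(N^{-41/40}))\E z_i$ and $\E z_{i+1}^2\le(1+O(1/N))\E z_i^2$, which gives the first two assertions. The third holds because the total drift is $O(N^{-1/40})$ and the martingale part has variance $O(1/N)$.
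\end{proof}

Let $\phi\colon\binom VK\to[0,1]$, with $z$ as above, and put $Z:=\frac1N\sum_{i=1}^N\phi(X_i)$. Let $\tilde f:=\frac INf+1-\frac IN$, so that $|\tilde f-f|\le\eta/2$. We show that
\begin{equation}\label{eq:Z}
\E Z=\av{\tilde f\phi}+o(z),\qquad\E Z^2=O(z^2).
\end{equation}
For $i<I$, the conditional mean of $\phi(X_{i+1})$ differs from $\av{f\phi}_{U_i}$ by
\[ O\big(\phi_i\,(|\av f_{U_i}-1|+\one[\text{one of }U_0,\dots,U_i\text{ is not calm}])\big). \]
This has expectation $o(z)$ by the Cauchy--Schwarz inequality, Claim~\ref{clm:calm}, and Claim~\ref{clm:test} for $\phi$ and $\rho f$. Claim~\ref{clm:test} for $\rho f\phi$ now gives $\E\phi(X_{i+1})=\av{f\phi}+o(z)$. For $i\ge I$ we have $\E\phi(X_{i+1})=\E\phi_I=\av\phi+o(z)$. This proves the first estimate.

For the second, $\sum_{i\le I}\phi(X_i)$ is the sum of a predictable part $O(\sum_{i<I}\phi_i)$ and a martingale of variance $O(Nz)$. Given $U_I$, the second moment of $\sum_{i>I}\phi(X_i)$ is at most $N\phi_I+N^2\av{\phi\,T\phi}_{U_I}=O(N\phi_I+N^2\phi_I^2)$. As $Nz\ge1$, Claim~\ref{clm:test} completes the proof of~\eqref{eq:Z}.

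Let $h_0,h_0'$ be the densities of our random frame. Apply~\eqref{eq:Z} to the indicator $\phi$ of $\{h_0>\tilde f+\eta/2\}$. We get $\frac\eta2\av\phi=o(\av\phi+1/N)$, so $\av\phi=o(1/N)$ and $\E Z=o(1/N)$. Thus with probability $1-o(1)$, no $X_i$ lies in this set. In the same way, Claim~\ref{clm:test} shows that $h_0'(W)\le2$ with probability $1-o(1)$.

Restrict the measure to the event $\cE$ that both statements hold. The new densities satisfy $h\le f+\eta$ and $h'\le2$. By~\eqref{eq:Z} and the Cauchy--Schwarz inequality, $\E[Z(1-\one_\cE)]=o(z)$ for every $\phi$. So $\av{(h-\tilde f)\phi}=o(\av\phi+1/N)$, and it follows that $\cA:=\{h<\tilde f-\eta/2\}$ has $\av{\one_\cA}=o(1/N)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:weighted}}\label{sec:dual}
Suppose that there is no such measure. By Farkas' lemma, there are functions $y$ on $K$-sets and $y'\ge0$ on $K'$-sets, with $\|y\|_1+\|y'\|_1=1$, such that $\av{fy}<-\eta$ and
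\begin{equation}\label{eq:dual}
y'(W)+\sum_{i=1}^Ny(X_i)\ge0\quad\text{for every frame.}
\end{equation}
Let $y_+$ and $y_-$ be the positive and negative parts of $y$. Apply Lemma~\ref{lem:process} with $\eta/2$, and integrate~\eqref{eq:dual} to get
\[ 0\le\av{hy}+2/N\le\av{fy}+\eta/2+\rho^{-1}\av{y_-\one_\cA}+2/N. \]
To reach a contradiction, it suffices to show that $\av{y_-\one_\cA}=o(1)$.

For $t>0$, let $\psi_t$ be the indicator of $\{X\in\cA:y(X)<-t\}$, and let $a(t):=\av{\psi_t}=o(1/N)$. Then $\av{y_-\one_\cA}=\int_0^\infty a(t)\,dt$, and the range $t\le2N$ contributes $o(1)$. Put $\ell:=\psi_t^{[1]}$. Fact~\ref{fact}(ii) gives $\|\ell\|_4=O(N^{1/4}\|\ell\|_2)$, and $\|\ell\|_2^2=\av{\psi_t\ell}\le a(t)^{3/4}\|\ell\|_4$. Hence, uniformly in $t$,
\begin{equation}\label{eq:levelone}
\|\psi_t^{[1]}\|_2=O\big(N^{1/4}a(t)^{3/4}\big)=o\big(\sqrt{a(t)}\big).
\end{equation}

Let $t\ge2N$, and put $\phi_t:=\min(1,y_+/t)$ and $\phi_t':=\min(1,y'/t)$. By~\eqref{eq:dual}, every frame with $\psi_t(X_1)=1$ has $\phi_t'(W)+\sum_{i\ge2}\phi_t(X_i)\ge1$. Also, $N\av{\phi_t}+\av{\phi_t'}\le\frac12$. Averaging over all frames, and using Fact~\ref{fact}(i) and~\eqref{eq:levelone}, we obtain
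\begin{align*}
a(t)&\le N\av{\psi_t\,T\phi_t}+\av{\psi_t\,T\phi_t'}\\
&\le\tfrac12a(t)+O\big(\|\psi_t^{[1]}\|_2+\sqrt{a(t)}/N\big)\big(\|\phi_t\|_2+\|\phi_t'\|_2\big)\\
&=\tfrac12a(t)+o\big(\sqrt{a(t)}\big)\big(\|\phi_t\|_2+\|\phi_t'\|_2\big).
\end{align*}
So $a(t)=o(\|\phi_t\|_2^2+\|\phi_t'\|_2^2)$, uniformly in $t$. Since $\int_0^\infty\min(1,b/t)^2\,dt=2b$ for $b\ge0$, the range $t\ge2N$ contributes $o(\|y\|_1+\|y'\|_1)=o(1)$. \qed

\subsection{Plans}
A \emph{plan} is a partition of $V$ into parts of size $2k$ or $3k$, together with a probability distribution on the splittings of each part. For a family $\sigma$ of one or two $k$-sets, let $p(\sigma)$ be the probability that $\sigma$ is contained in the random splitting of a single part. For $v\in V$, let $\nu(v)$ be the probability that the splitting of the part containing $v$ is not contained in $G$.

\begin{lemma}\label{lem:plan}
Let $1/k,1/m\ll\alpha$, and let $G$ be $r$-regular and $(\alpha,e^{-\alpha k})$-rich. There is a random plan such that, for all distinct $k$-sets $x,x'$ and all $v\in V$, we always have $p(x)\le2^{-k}$, and
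\[ \E p(x)\le1/r,\qquad\E p(x,x')\le2^{-k}/q,\qquad\E\nu(v)\le e^{-\alpha k/5}. \]
\end{lemma}
\begin{proof}
Implicit constants may depend on $\alpha$. Let $\zeta:=e^{-\alpha k/4}$, and let $g$ be the regular function which equals $1$ on edges and $\zeta$ on other $k$-sets. For a splitting $\sigma$, put $g(\sigma):=\prod_{x\in\sigma}g(x)$. For $|U|\in\{2k,3k\}$, let $Z(U)\in[\zeta^3,1]$ be the mean of $g(\sigma)$ over the splittings of $U$.

\begin{claim}\label{clm:Z}
Let $C_0:=5/\alpha^2$. For every $k$-set $x$ we have $Tg(x)\ge\alpha/2$. For $j\in\{2,3\}$, the mean of $1/Z(U)$ over the $jk$-sets $U\supseteq x$ is at most $C_0$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $x_0\subseteq x$. By averaging, at most an $e^{-\alpha k}$-proportion of the $2k$-sets $U\supseteq x_0$ are not $\alpha$-good. At least a $(1-2/m)^{2k}$-proportion satisfy $U\cap x=x_0$. So at most an $e^{-0.9\alpha k}$-proportion of those with $U\cap x=x_0$ are not $\alpha$-good. Good sets induce density at least $\alpha$, so the case $x_0=\emptyset$ gives $Tg(x)\ge\alpha/2$.

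For $j=2$, the mean is at most $1/\alpha+e^{-\alpha k}\zeta^{-3}$. For $j=3$, Markov's inequality shows that in all but a $(4/\alpha)e^{-0.9\alpha k}$-proportion of the $3k$-sets $W\supseteq x$, at most an $\alpha/4$-proportion of the $2k$-subsets are not good. Such a set $W$ induces density at least $\alpha/2$. Hence at least an $\alpha/4$-proportion of its $k$-subsets are edges with a good complement in $W$, and $Z(W)\ge\alpha^2/4$. The other sets $W$ contribute at most $1$ to the mean.
\end{proof}

The \emph{load} of a measure $P$ on plans is the function $x\mapsto q\int p(x)\,dP$. It is regular, and its mean is the total mass of $P$.

\begin{claim}\label{clm:step}
Let $w$ be regular with $g/4\le w\le3g/4$. There is a measure on plans whose load $\ell$ satisfies $|\ell-w|\le g/8$, and such that
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item the plans having a given set $U$ as a part have measure $O(m/\binom n{|U|})$;
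\item on each part $U$, the probability of a splitting $\sigma$ is $O(g(\sigma)/Z(U))$ times its probability under the uniform distribution.
\end{enumerate}
\end{claim}
\begin{proof}[Proof of Claim]
For disjoint $k$-sets, let $b(x,x'):=g(x)g(x')/Z(x\cup x')$. Write $\E_{x'}$ for the mean over $k$-sets $x'$ disjoint from $x$. Let $\theta:=1/(8C_0)$ and $w'(x):=w(x)-\theta\,\E_{x'}b(x,x')$. By Claim~\ref{clm:Z}, $g/8\le w'\le g$.

We seek a symmetric function $b'$ on disjoint pairs with $0\le b'(x,x')\le(80/\alpha)g(x)g(x')$ and $\E_{x'}b'(x,x')=w'(x)$. By the max-flow min-cut theorem and symmetrization, it exists if all families $\cA,\cB$ of $k$-sets satisfy
\begin{equation}\label{eq:cut}
\av{w'\one_\cA}+\av{w'\one_\cB}-\av{w'}\le\frac{80}\alpha\av{g\one_\cA\,T(g\one_\cB)}.
\end{equation}
We may assume that the left side is positive and that $a:=\av{g\one_\cA}\le\av{g\one_\cB}$. Then the left side is at most $a$, and $\av{g(1-\one_\cB)}\le8a$. If $a\le\alpha/40$, then Claim~\ref{clm:Z} and Fact~\ref{fact}(i) give
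\[ \av{g\one_\cA\,T(g\one_\cB)}\ge\alpha a/2-8a^2-6a/m\ge\alpha a/4. \]
Otherwise this quantity is at least $a^2-2/m\ge\alpha a/80$. This proves~\eqref{eq:cut}.

Put $\omega:=\theta b+b'$, so that $\omega=O(b)$ and $\E_{x'}\omega(x,x')=w(x)$. For a $2k$-set $U$, let $f(U)$ be the mean of $\omega$ over the splittings of $U$. Then $\theta\le f\le\theta+80/\alpha$, and $f$ is regular because $w$ is. Apply Lemma~\ref{lem:weighted} with $K=2k$, $N=\lfloor m/2\rfloor-1$, $K'\in\{2k,3k\}$, and $\eta$ small in terms of $\alpha$. Turn each frame into a plan by splitting each $X_i$ with probability proportional to $\omega$, and $W$ with probability proportional to $g(\sigma)$. Then (P1) and (P2) hold. The parts $X_i$ contribute
\[ \frac{2N}m\,\E_{x'}\Big[\omega(x,x')\frac{h(x\cup x')}{f(x\cup x')}\Big]=(1\pm3/m)(1\pm\eta/\theta)\,w(x) \]
to $\ell(x)$. By Claim~\ref{clm:Z}, the part $W$ contributes at most $\frac3m\eta NC_0g(x)$. Hence $|\ell-w|\le g/8$.
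\end{proof}

We now remove the error by iteration. Put $g_0:=g$. Given a regular $g_j$ with $|2^jg_j-g|\le g/4$, apply Claim~\ref{clm:step} to $w=2^jg_j-g/2$. This gives a measure $P_j$ with load $\ell_j$. The function $g_{j+1}:=g_j-2^{-j}\ell_j$ is regular and satisfies $|2^{j+1}g_{j+1}-g|=2|w-\ell_j|\le g/4$. So $\sum_j2^{-j}P_j$ has load exactly $g$ and mass $\av g\ge\alpha/2$. Normalizing gives a random plan which satisfies (P1) and (P2), with $\E p(x)=g(x)/(q\av g)\le1/r$.

By (P2), $p(x)=O(\zeta^{-3}/\binom{2k}k)\le2^{-k}$. By (P1) and (P2),
\[ \E p(x,x')=O\Big(m\zeta^{-3}\Big/\tbinom nk\tbinom{n-k}k\Big)\le2^{-k}/q. \]
Finally, a splitting not contained in $G$ has $g(\sigma)\le\zeta$. So (P1), (P2) and Claim~\ref{clm:Z} give $\E\nu(v)=O(C_0\zeta)\le e^{-\alpha k/5}$.
\end{proof}

\section{Cover-down lemma}\label{sec:cover}
We first round the fractional solution. Since $n$ may be arbitrarily large compared with $k$, some $k$-sets will be overloaded by a random collection of plans. We show that they have little effect at every vertex.

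\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Let $\gamma:=e^{-2ck}$, and take $t:=\lfloor(1-4\gamma)r\rfloor$ independent plans from Lemma~\ref{lem:plan}, with functions $p_i$ and $\nu_i$. For a family $\sigma$ of one or two $k$-sets, put $\Lambda(\sigma):=\sum_ip_i(\sigma)$. Let $\Lambda_v(\sigma)$ be the contribution of the parts containing $v$. Define $\chi_\sigma$ to increase linearly from $0$ to $1$ on $[1-3\gamma,1-2\gamma]$ if $|\sigma|=1$, and on $[0,2^{-k/2}]$ if $|\sigma|=2$, and to be constant on either side of that interval. Call $\sigma$ \emph{overloaded} if $\chi_\sigma(\Lambda(\sigma))=1$. Put
\[ Y_v:=\sum_{i=1}^t\nu_i(v)+\sum_\sigma\Lambda_v(\sigma)\,\chi_\sigma(\Lambda(\sigma)). \]

Condition on one plan, which contributes at most $2^{-k}$ to $\Lambda(\sigma)$. If $|\sigma|=1$, the contribution of the others has mean at most $1-4\gamma$ and variance at most $2^{-k}$. If $|\sigma|=2$, it has mean at most $2^{-k}$. So the conditional mean of $\chi_\sigma(\Lambda(\sigma))$ is at most $\gamma^2$, by Chebyshev's inequality in the first case and directly in the second. A splitting of one part contains at most six families $\sigma$, so $\E Y_v\le7\gamma^2q$.

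Adding one plan to a collection of plans increases $Y_v$ by at least $0$ and at most $7+\sum_\sigma p(\sigma)/\gamma\le3m/\gamma$. Indeed, $\chi_\sigma(\Lambda(\sigma))$ can only change if $\sigma$ is not yet overloaded, and then the old value of $\Lambda(\sigma)$ times the largest slope of $\chi_\sigma$ is at most $1/\gamma$. By Theorem~\ref{thm:McD},
\[ \bP[Y_v>8\gamma^2q]\le\exp\big(-\gamma^6q/(18m^2)\big)<1/n. \]
Fix plans with $Y_v\le8\gamma^2q$ for all $v$.

Call a splitting of a part \emph{usable} if it is contained in $G$ and contains no overloaded family. Discard each part whose splitting is usable with probability less than $1-\gamma$. Each vertex $v$ lies in at most $Y_v/\gamma\le8\gamma q$ discarded parts.

Let $A$ be the set of remaining parts, distinguishing parts of different plans, and let $B:=G$. For each $U\in A$ and each usable splitting $\sigma$ of $U$, of probability $\pi$ say, take $\lfloor100^k\pi\rfloor$ copies of the edge $\{U\}\cup\sigma$. Vertices of $B$ have degree at most $D:=(1-2\gamma)100^k$. A part has at most $27^k$ splittings, so vertices of $A$ have degree at least $(1-\gamma)100^k-27^k\ge(1+\gamma/2)D$. Any two vertices lie in at most $2^{-k/2}100^k\le D^{0.95}$ edges. As $c$ is small, Theorem~\ref{thm:DP} gives edge-disjoint splittings in $G$ of all remaining parts.

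These form $t$ matchings, to which we add $r-t$ empty ones. Each vertex is missed at most $8\gamma q+4\gamma q+1\le e^{-ck}q$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Choose $\beta$ with $1/k,1/m\ll\beta\ll\mu$. We first turn all but $d'\le k^4\gamma q$ of the matchings into perfect matchings. If $m<k^3$, then at most $n\gamma q\le k^4\gamma q$ of them are not perfect, and we discard these.

Suppose that $m\ge k^3$. Discard the at most $k^3\gamma q$ matchings which miss more than $n/k^3$ vertices. For every other matching, split the missed vertices into $k$-sets, called \emph{holes}. There are at most $\gamma qm$ holes in total. We treat them in turn using Lemma~\ref{lem:flex}(a), replacing the hole and $2k-1$ original edges of its matching by unused edges of $H$. Each step involves $2k^2$ vertices.

Call a vertex \emph{saturated} once it has been involved in at least $k^4\gamma q$ steps. There are never more than $2m/k^2$ saturated vertices. So the current matching has at least $(1-4/k^2)m$ original edges with no saturated vertex, and we take these as $M$. Each vertex is then involved in at most $k^4\gamma q+1+\gamma q\le2k^4\gamma q\le d$ steps. In particular, the unused part of $H$ remains $(\mu,2d/q)$-robust, and every step is possible.

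In both cases we now have $r-d'$ edge-disjoint perfect matchings, and the edges of $G$ outside them are $k^5\gamma$-sparse. By Lemma~\ref{lem:complete}, these edges and some unused edges of $H$ form $d+d'\le2d$ further perfect matchings. The union of all $r+d$ perfect matchings contains $G$, so its edges in $H$ form a $d$-regular $k$-graph.
\end{proof}

\section{Absorption lemma}\label{sec:absorb}
We first solve the absorption problem with arbitrary $k$-sets and arbitrary multiplicities. We then simulate these $k$-sets inside $H$.

\subsection{Trades}
Consider formal integer combinations $z$ of $k$-sets, and put $\partial z(v):=\sum_{x\ni v}z(x)$. A \emph{trade} is a combination $\tau=\tau^+-\tau^-$, where $\tau^+$ and $\tau^-$ are distinct splittings of the same $2k$-set. This set is the \emph{core} of $\tau$. Generating the kernel of $\partial$ by such relations is a classical idea (see Graver and Jurkat~\cite{GJ}). We need a generating family in which no vertex is overused.

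\begin{lemma}\label{lem:trades}
Let $k$ and $m$ be large, let $\theta\ge e^{-k}$, and let $R$ be a $\theta$-sparse $k$-graph. There is a multiset $\cT$ of trades, with a $k^4\theta$-sparse family of cores, such that every $z$ with $|z|\le\one_R$ and $\partial z=0$ is the sum of a submultiset of $\cT$.
\end{lemma}
\begin{proof}
Identify $V$ with $\bZ_n$. Let $I_w:=\{w,\dots,w+k-1\}$ and $J_w:=\{w,\dots,w+10k\}$. For $u\ne w$, fix a $(k-1)$-set $S_{uw}\subseteq J_w\setminus\{u,w\}$. Put $[u,w]:=(S_{uw}+u)-(S_{uw}+w)$ and $[w,w]:=0$. Call the sets $I_w$, $S_{uw}+u$ and $S_{uw}+w$ \emph{basic}. There are at most $3n^2$ basic sets. Define a linear map $\Phi_w$ by
\[ \Phi_wx:=I_w+\sum_{u\in x}[u,w]-\sum_{u\in I_w}[u,w]. \]
Then $\partial\Phi_wz=\partial z$. Since $\sum_xz(x)=\frac1k\sum_u\partial z(u)$, the combination $\Phi_wz$ depends only on $\partial z$, and
\begin{equation}\label{eq:Phi}
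\|\Phi_wz\|\le5\|\partial z\|,
\end{equation}
where $\|\cdot\|$ denotes the sum of the absolute values of the coefficients.

We claim that $x-\Phi_wx$ is a sum of at most $3k$ trades with cores in $x\cup J_w$. Pass from $x$ to $I_w$ by at most $k$ exchanges $S+u\to S+v$, with $u\in x\setminus I_w$ and $v\in I_w\setminus x$. For each exchange, choose a $(k-1)$-set $S'\subseteq J_w$ avoiding $S\cup\{u,v,w\}$ and, when they are defined, $S_{uw}$ and $S_{vw}$. One trade turns $(S+u)-(S+v)$ into
\[ (S'+u)-(S'+v)=\big((S'+u)-(S'+w)\big)-\big((S'+v)-(S'+w)\big). \]
At most two more turn this into $[u,w]-[v,w]$. Summing over the exchanges proves the claim. Let $\cT(x,w)$ consist of these trades and their negatives.

Choose a vertex $w(e)\in e$ for every $e\in R$, and put $c(x):=\sum_{e\in R}|(\Phi_{w(e)}e)(x)|$. Let $\cT$ consist of
\begin{enumerate}[label=(\arabic*),nosep]
\item one copy of $\cT(e,w(e))$ for every $e\in R$;
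\item $\lfloor c(x)/n\rfloor$ copies of $\cT(x,w)$ for every basic $x$ and every $w\in V$;
\item $n^4$ copies of $\cT(x,0)$ for every basic $x$.
\end{enumerate}
A vertex $v$ lies in $e\cup J_{w(e)}$ for at most $11k\theta q$ edges $e\in R$. Hence (1) has $O(k^2\theta q)$ cores containing $v$. By~\eqref{eq:Phi} we also get $\sum_{x\ni v}c(x)=O(k^2\theta q)$, and so $\frac1n\sum_xc(x)=O(k\theta q)$. As $v$ lies in $O(k)$ sets $J_w$, family (2) has $O(k^3\theta q)$ cores containing $v$. Family (3) has at most $n^7\le\theta q$ trades in total. So the cores are $k^4\theta$-sparse.

Now let $|z|\le\one_R$ and $\partial z=0$. Put $z_1:=\sum_{e\in R}z(e)\Phi_{w(e)}e$, so that $|z_1|\le c$ and $\partial z_1=0$. Obtain $z_2$ from $z_1/n$ by rounding each coefficient towards zero, and let $z_3:=z_1-nz_2+\sum_w\Phi_wz_2$. All three combinations are supported on basic sets. We have $\|z_1-nz_2\|\le3n^3$, and hence $\|\partial z_2\|\le3kn^2$. By~\eqref{eq:Phi}, $\|z_3\|\le3n^3+15kn^3\le n^4$. Also $\partial z_3=0$, so $\Phi_0z_3=0$. Therefore
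\[ z=\sum_{e\in R}z(e)(e-\Phi_{w(e)}e)+\sum_{w\in V}(z_2-\Phi_wz_2)+(z_3-\Phi_0z_3). \]
The three terms are sums of submultisets of (1), (2) and (3), respectively.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:absorb}}
We replace a $k$-set $x$ by a matching on $x$ and some additional vertices, following the `fake edges' of Cheng, Glock and Lane~\cite{CGL}. After this replacement, different copies of $x$ are no longer interchangeable. Montgomery's template restores the flexibility that we need at constant cost.

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Choose $\beta$ with $1/k,1/m\ll\beta\ll\mu$, and take $\cT$ from Lemma~\ref{lem:trades}. Call $L\subseteq R$ \emph{admissible} if it has the same degrees as $R_0$. For each admissible $L$, fix $\cT_L\subseteq\cT$ with sum $\one_L-\one_{R_0}$.

Create a \emph{node} for each $\tau\in\cT$, with the same core as $\tau$, and a node with core $e$ for each $e\in R$. Given $L$, the nodes \emph{request} $k$-sets as follows. The node $\tau$ requests the two members of $\tau^+$ if $\tau\in\cT_L$, and those of $\tau^-$ otherwise. The node $e$ requests $e$ if $e\notin L$, and nothing otherwise. The sum of all requests is
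\[ \sum_{\tau\in\cT}\tau^-+(\one_L-\one_{R_0})+(\one_R-\one_L). \]
So each $k$-set $x$ is requested a number of times $c_x$ which does not depend on $L$.

Suppose that $D_x\ge1$ nodes request $x$ for some admissible $L$. Take the graph from Lemma~\ref{lem:template} with $h=\max(D_x,h_0)$. Identify $D_x$ vertices of $Z$ with these nodes, keep $h-c_x$ other vertices of $Z$, and delete the rest of $Z$. The kept vertices and the vertices of $Y$ become new nodes, which have core $x$ and always request $x$. Call the vertices of $X$ \emph{tokens of type $x$}. Do this for every $x$.

For every admissible $L$, we can now assign each token to an adjacent node so that each node receives exactly one token of each type that it requests, and no others. A token has at most $100$ neighbours, and a node has at most $400$. The family of cores of nodes and the family of types of tokens are both $O(k^4\theta)$-sparse.

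We treat the tokens in turn. For a token $\xi$ of type $x$, apply Lemma~\ref{lem:flex}(c) to the unused edges of $H$. Let $B$ be the union of
\begin{itemize}[nosep]
\item the cores of the nodes adjacent to $\xi$;
\item the sets $Q_{\xi'}$ already chosen for tokens $\xi'$ that share a neighbour with $\xi$;
\item the vertices which lie in at least $k^7\theta q$ of the sets $Q_{\xi'}$ chosen so far.
\end{itemize}
We obtain a set $Q_\xi$. If $\xi$ has degree $j$, we keep the matching on $Q_\xi\cup x$ and $j-1$ of the matchings on $Q_\xi$. To see that this is possible, note that there are $O(k^4\theta qm)$ tokens, so the sets $Q_\xi$ have total size $O(k^5\theta qn)$. Thus $|B|=O(k+\beta^2n+n/k^2)\le\beta n$. The edges used are $O(k^7\theta)$-sparse, so the unused part of $H$ is $\mu$-flexible.

For a node $a$, let $W_a$ be the disjoint union of its core and the sets $Q_\xi$ of its neighbours. These sets have size divisible by $k$ and at most $\min(k^3,\beta n/2)$, and they form a $k^8\theta$-sparse family. Apply Lemma~\ref{lem:complete} to this family and the unused part of $H$, with $d=\lceil k^{12}\theta q\rceil$. Let $A$ be the union of the resulting $d$ matchings and the matchings kept for the tokens.

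Let $L$ be admissible, and assign the tokens as above. Each token $\xi$ of type $x$ gives its matching on $Q_\xi\cup x$ to the node to which it is assigned, and one matching on $Q_\xi$ to each of its other neighbours. Each edge $e\in L$ is given to the node $e$. Every node $a$ now holds a matching with vertex set $W_a$. Combining these with the matchings from Lemma~\ref{lem:complete}, class by class, gives a $1$-factorization of $A\cup L$.
\end{proof}

\section{Proof of main theorem}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:rich}]
Let $G$ be regular and $(\alpha,e^{-\alpha k})$-rich. Choose constants with
\[ 1/k,1/m\ll\mu\ll\nu\ll c\ll\alpha, \]
and put $p:=e^{-\nu k}$. Place each edge of $G$ independently in at most one of $G_1,G_2,R'$, with probabilities $\frac13,\frac13,p$. By Lemma~\ref{lem:random}, there is an outcome in which $G_1$ and $G_2$ are $(\alpha/36,2e^{-\alpha k})$-rich, and $R'$ is $2p$-sparse and $(\alpha p^2/4,2e^{-\alpha k})$-rich. By Lemma~\ref{lem:robust}, $G_2$ is $(\mu,2\sqrt p)$-robust and $R'$ is $(\mu,p^3)$-robust.

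Let $d:=\lceil2k^4pq\rceil$ and $d_1:=\lfloor p^4q\rfloor$. By Lemma~\ref{lem:complete}, there is a union $R$ of $d$ edge-disjoint perfect matchings with $R'\subseteq R\subseteq R'\cup G_2$. Let $R_0$ be the union of $d-d_1$ of them. The $k$-graph $G_2-R$ is $(\mu,\sqrt p)$-robust, and $k^{13}d/q\le\sqrt p$. So Lemma~\ref{lem:absorb}, with $\theta=d/q$, gives $A\subseteq G_2-R$ such that $A\cup L$ has a $1$-factorization for every $(d-d_1)$-regular $L\subseteq R$. Taking $L=R_0$ shows that $A$ is regular.

Thus $G':=G-A-R$ is regular. It contains $G_1$, so Lemma~\ref{lem:approx} applies to it with $\alpha/36$ in place of $\alpha$. We have $d_1\ge k^9e^{-ck}q$ and $3d_1/q\le p^3$. Lemma~\ref{lem:cover} therefore gives a $d_1$-regular $H'\subseteq R'$ such that $G'\cup H'$ has a $1$-factorization. The remaining edges form $A\cup(R-H')$, which has a $1$-factorization because $R-H'$ is $(d-d_1)$-regular.
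\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps<\frac12$. By Lemma~\ref{lem:dirac} and Theorem~\ref{thm:rich}, there is $k_0=k_0(\eps,s)$ such that the conclusion holds whenever $k\ge k_0$ and $n\ge k_0k$. For $s<k<k_0$, it holds for all large $n$ by Theorem~\ref{thm:HZ} with $\ell=k-s$. Choose $C\ge k_0$ to exceed these finitely many bounds on $n$.
\end{proof}

\section{Lower bound constructions}\label{sec:lower}
Our first construction modifies the usual parity obstruction (see~\cite{CGL}). We add many edges of the missing parity, but too few to supply one to every matching in a $1$-factorization.

\begin{prop}\label{prop:parity}
Let $m\ge3$ be odd and let $\gamma>0$. For infinitely many $k$, there is a regular $k$-graph $G$ on $n=mk$ vertices with $\delta_{k-1}(G)\ge(\frac12-\gamma)n$ and no $1$-factorization.
\end{prop}
\begin{proof}
Fix a large integer $b$, let $\Gamma:=\bZ_{(m-1)b+1}$, and let $D\subseteq\Gamma$ have size $b$. Then $\pi:=b/|\Gamma|$ is slightly less than $1/(m-1)$. Let $k\to\infty$ through multiples of $4|\Gamma|$. Label the vertices with elements of $\bZ_2\times\Gamma$, using each label equally often. Write $(i(x),j(x))$ for the sum of the labels in $x$. Call a $k$-set \emph{skewed} if the number of its vertices with some label differs from $k/(2|\Gamma|)$ by more than $k^{2/3}$. Let $G$ consist of the $k$-sets $x$ such that $i(x)=1$, or $j(x)\in D$, or $x$ is skewed. Translating all labels preserves these conditions, so $G$ is vertex-transitive and hence regular.

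Let $S$ be a $(k-1)$-set. If all its extensions are skewed, it has degree $n-k+1\ge n/2$. Otherwise each label occurs $(1+o(1))(n-k)/(2|\Gamma|)$ times outside $S$. Its degree is then at least $(1+\pi-o(1))(n-k)/2\ge(\frac12-\gamma)n$, provided that $b$ is large enough.

Almost all $k$-sets are not skewed, so the same count shows that the label sum of a random $k$-set is asymptotically uniform. Hence the proportion of edges with $i(x)=0$ is $\pi/(1+\pi)+o(1)<1/m$. But $i(V)=0$ and $m$ is odd, so every perfect matching contains such an edge.
\end{proof}

In this example, $\delta_{k-1}(G)/(n-k+1)$ is at least $\frac12+\frac1{2(m-1)}-2\gamma$ for large $k$. By averaging, the same bound holds for $\delta_{k-s}(G)/\binom{n-k+s}s$. So the conclusion of Theorem~\ref{thm:main} fails for every odd ratio $m$ with $3\le m<1+\frac1{2\eps}$. In particular, no constant $C$ works for $\eps\le0$.

The next construction shows that $C$ cannot be independent of $s$. It also shows that no minimum vertex degree version of Theorem~\ref{thm:main} holds for $k\ge2\sqrt{n\log n}$.

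\begin{prop}\label{prop:cyclic}
Let $1\le s<k$, where $3\le k\le n/2$ and $k\mid n$. If $ks\ge2n\log n$, then there is a regular $k$-graph $G$ on $n$ vertices with $\delta_{k-s}(G)\ge(1-1/n)\binom{n-k+s}s$ and no $1$-factorization.
\end{prop}
\begin{proof}
Let $V=\bZ_n$ and $e:=\{0,\dots,k-2\}\cup\{k\}$. Let $G$ consist of the translates of $e$ and all $k$-sets which meet every translate of $e$. This $k$-graph is invariant under translation, so it is regular. A random extension of a $(k-s)$-set misses some translate with probability at most $n(1-k/n)^s\le1/n$. A perfect matching containing $e$ must consist of translates of $e$. There is no such matching, because every translate containing $k-1$ meets $e$.
\end{proof}

\section{Concluding remarks}\label{sec:conc}
We have shown that the minimum degree version of Baranyai's theorem holds for uniformities up to a constant fraction of $n$. Proposition~\ref{prop:parity} suggests that if degrees are measured against $n$, rather than against $n-k+1$, then no restriction on $k$ is needed at all.

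\begin{conj}
For every $\eps>0$ there exists $n_0$ such that, for all $n\ge n_0$ and all $k\ge2$ dividing $n$, every regular $k$-graph $G$ on $n$ vertices with $\delta_{k-1}(G)\ge(\frac12+\eps)n$ admits a $1$-factorization.
\end{conj}

For each $\eps$, Theorem~\ref{thm:main} proves this for all but finitely many values of $n/k$. We have not been able to treat the remaining ratios, even fractionally.

It would also be interesting to know how the range of $k$ depends on the type of degree. By Proposition~\ref{prop:cyclic}, a positive answer to the following question would be best possible up to a logarithmic factor.

\begin{problem}
Does Theorem~\ref{thm:main} hold for all $1\le s<k$ and $n\ge Cks$, with $C$ depending only on $\eps$?
\end{problem}

\end{document}
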